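\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\nd}{\noindent}
\newcommand{\T}{{\rm T}}
\newcommand{\Aut}{\mathop{\rm Aut}\nolimits}
\newcommand{\lcm}{\mathop{\rm lcm}\nolimits}
\newcommand{\mdeg}{\mathop{\rm mdeg}\nolimits}
\newcommand{\N}{{\bf N}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\Zn}{{\bf N}_0}
\newcommand{\w}{{\bf w}}
\newcommand{\x}{{\bf x}}
\newcommand{\y}{{\bf y}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bb}{{\bf b}}
\newcommand{\bc}{{\bf c}}
\newcommand{\bd}{{\bf d}}
\newcommand{\ff}{{\bf f}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\one}{{\bf 1}}
\newcommand{\kx}{k[{\bf x}]}
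\newcommand{\ky}{k[{\bf y}]}
\newcommand{\degw}{\deg_{\w}}
\newcommand{\degd}{\deg_{\bd}}
\newcommand{\M}{\mathcal{M}}

\begin{document}

\title{A Jung-van der Kulk type theorem for the multidegrees
of polynomial automorphisms in $n$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the theorem of Jung and van der Kulk, one of the two degrees of a
polynomial automorphism in two variables divides the other. In more
variables, restrictions on multidegrees have been found only for tame
automorphisms in three variables. In this paper, we prove that the degrees
$d_1,\ldots ,d_n$ of every automorphism, over any field, satisfy a nontrivial
relation $\sum a_id_i=\sum b_id_i\leq \sum d_i-n+1$ with nonnegative integer
coefficients. This gives a negative answer to the question whether every
$n$-tuple is a multidegree. Together with a partial converse, it determines
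the set of multidegrees, for every $n$, up to a subset of relative density
zero. The proof rests on a Shestakov-Umirbaev inequality which needs no
assumption on the ideal of relations among the leading forms.
\end{abstract}

\section{Introduction}

Let $k$ be a field of arbitrary characteristic, let $n\geq 2$, and put
$\kx =k[x_1,\ldots ,x_n]$. We identify $F\in \Aut _k\kx $ with the tuple
$(f_1,\ldots ,f_n)$, where $f_i=F(x_i)$. The affine automorphisms and the
{\it elementary} automorphisms, i.e., those which move at most one variable,
generate a subgroup $\T _n(k)$. Its elements are called {\it tame}, and all
other automorphisms {\it wild}. The tuple of total degrees
$$
\mdeg F=(\deg f_1,\ldots ,\deg f_n)
$$
is the {\it multidegree} of $F$. For $S\subset \Aut _k\kx $, we write
$\mdeg S$ for the set of multidegrees of the elements of $S$. We write $\N $
for the positive integers, and put $\Zn =\N \cup \{ 0\} $.

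\begin{problem}\label{prob}
Describe the subsets $\mdeg \T _n(k)\subset \mdeg (\Aut _k\kx )$ of $\N ^n$.
\end{problem}

For $n=2$, Jung~\cite{Jung} and van der Kulk~\cite{Kulk} showed that both sets
consist of the pairs in which one entry divides the other. For $n\geq 3$,
sufficient conditions for belonging to $\mdeg \T _n(k)$ were given by
Kara\'s~\cite[Proposition 2.2]{345} and, when $n=3$, by
Zygad\l o~\cite{Zyg}. In the other direction, Kara\'s~\cite{345} proved in
characteristic zero that $(3,4,5)\notin \mdeg \T _3(k)$. Many theorems of this
type followed (e.g., \cite{Karas,KZ,SunChen}), and Kuroda~\cite{KarasType}
unified them. They all depend on the Shestakov-Umirbaev theory~\cite{SU',SU}
of tame automorphisms in three variables. So they give no restriction on wild
automorphisms, and none when $n\geq 4$. Zygad\l o~\cite{Zyg} records as open
the question whether every element of $\N ^n$ is the multidegree of an
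automorphism. We know of no tuple with $n\geq 3$ which has been excluded.

The purpose of this paper is to answer this question, and to solve
Problem~\ref{prob} asymptotically for all $n$ and $k$. For a tuple
$\bd =(d_1,\ldots ,d_m)$ of positive numbers, put $|\bd |=d_1+\cdots +d_m$ and
$$
\rho (\bd )=\min \{ \ba \cdot \bd \mid \ba ,\bb \in \Zn ^m,\
\ba \neq \bb ,\ \ba \cdot \bd =\bb \cdot \bd \} ,
$$
with $\min \emptyset =\infty $. Thus, $\rho (\bd )$ is the least number which
is a sum of $d_i$'s in two different ways.

\begin{theorem}\label{thm:total}
The following hold for each $\bd \in \N ^n$.

\nd {\rm (i)} If $\bd $ belongs to $\mdeg (\Aut _k\kx )$, then
$\rho (\bd )\leq d_1+\cdots +d_n-n+1$.

\nd {\rm (ii)} If $\rho (\bd )\leq \max \{ d_1,\ldots ,d_n\} $, then $\bd $
belongs to $\mdeg \T _n(k)$.
\end{theorem}

When $n=2$, we have $\rho (\bd )=\lcm (d_1,d_2)$, and each of the two
inequalities is equivalent to the divisibility condition of Jung and van der
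Kulk. For $n=3$, we have for instance $\rho (7,8,10)=24>23$. Hence, no
automorphism, tame or wild, has multidegree $(7,8,10)$.

The two conditions in Theorem~\ref{thm:total} almost agree. Set
$$
\M _n=\{ \bd \in \N ^n\mid \rho (\bd )\leq \max \{ d_1,\ldots ,d_n\} \} ,
$$
and let $\#_NS$ be the number of elements of $S\cap [1,N]^n$ for
$S\subset \N ^n$. The constants implied by $\ll $, $\gg $ and $\asymp $ depend
only on the number of variables, and $N$ is assumed to be large.

\begin{theorem}\label{thm:count}
We have $\M _n\subset \mdeg \T _n(k)\subset \mdeg (\Aut _k\kx )$, and each of
these three sets $S$ satisfies $\#_NS\asymp N^{n-1}(\log N)^{n-1}$. Moreover,
$$
\#_N\bigl(\mdeg (\Aut _k\kx )\setminus \M _n\bigr)\ll N^{n-1}(\log N)^{n-2}.
$$
\end{theorem}

So the multidegrees have density zero in $\N ^n$, and all but a proportion
$O(1/\log N)$ of them lie in the explicit set $\M _n$ and are realized by tame
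automorphisms. For $n=3$ in characteristic zero, the error term has the exact
order (Corollary~\ref{cor:wild}). We do not classify the tuples lying between
the two bounds of Theorem~\ref{thm:total}. In particular, we do not decide
whether a wild automorphism can have multidegree $(3,4,5)$.

The closest earlier result is due to Bonnet-V\'en\'ereau
\cite[Theorem 1.3]{BV}. In characteristic zero, they proved that if the ideal
of relations among the leading forms of $f_1,\ldots ,f_n$ is nonzero and {\it
principal}, then its generator has weighted degree at most $|\bd |-n+1$. This
hypothesis is not a condition on the multidegree. For $n\geq 3$, it fails
already when the leading forms are powers of one linear form. Our main step is
to remove it.

The paper is arranged as follows. Section~\ref{sect:main} states an inequality
of Shestakov-Umirbaev type, and deduces from it a weighted version of
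Theorem~\ref{thm:total} (i). The inequality is proved in
Section~\ref{sect:ineq} by means of the Cartier operator.
Section~\ref{sect:constr} contains the construction for
Theorem~\ref{thm:total} (ii), and Section~\ref{sect:count} the proof of
Theorem~\ref{thm:count}. Applications are collected in
Section~\ref{sect:appl}.

\section{Main results}\label{sect:main}

We begin with weighted degrees. Fix $\w \in (\R _{\geq 0})^n$. For a Laurent
polynomial $g=\sum c_{\bu }\x ^{\bu }$, let $\degw g$ be the maximum of
$\bu \cdot \w $ over the $\bu $ with $c_{\bu }\neq 0$, where
$\degw 0=-\infty $. The {\it leading form} $g^{\w }$ is the sum of the terms
attaining this maximum.

Put $\theta _i=dx_i/x_i$, and
$\theta _I=\theta _{i_1}\wedge \cdots \wedge \theta _{i_r}$ for
$I=\{ i_1<\cdots <i_r\} $. A differential $r$-form over
$k[x_1^{\pm 1},\ldots ,x_n^{\pm 1}]$ has a unique expression
\begin{equation}\label{eq:form}
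\eta =\sum _{\bu ,I}c_{\bu ,I}\x ^{\bu }\theta _I\qquad (c_{\bu ,I}\in k),
\end{equation}
and we set $\degw \eta =\max \{ \bu \cdot \w \mid c_{\bu ,I}\neq 0\} $. For
polynomial forms, this is the degree used in \cite{KarasType}. The definition
gives
$$
\degw g\eta =\degw g+\degw \eta ,\qquad \degw dg\leq \degw g,
$$
and $\degw \eta \wedge \eta '\leq \degw \eta +\degw \eta '$.

Let $\ff =(f_1,\ldots ,f_r)\in \kx ^r$, and assume that
\begin{equation}\label{eq:hyp}
\omega :=df_1\wedge \cdots \wedge df_r\neq 0
\quad \text{and}\quad d_i:=\degw f_i>0\ \text{ for all }i.
\end{equation}
Put $\bd =(d_1,\ldots ,d_r)$ and $\ff ^{\w }=(f_1^{\w },\ldots ,f_r^{\w })$.
The number
$$
\nabla (\ff )=|\bd |-\degw \omega \geq 0
$$
is V\'en\'ereau's {\it parachute}~\cite{Ven}. We grade
$\ky =k[y_1,\ldots ,y_r]$ by the weight $\bd $. By a {\it relation}, we mean a
nonzero $\bd $-homogeneous polynomial $R\in \ky $ with $R(\ff ^{\w })=0$. Let
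$\alpha (\ff )$ be the least $\bd $-degree of a relation, or $\infty $ if
there is none. Since a relation has at least two terms, we have
\begin{equation}\label{eq:rho}
\rho (\bd )\leq \alpha (\ff ).
\end{equation}
For $0\neq P\in \ky $, we have $\degw P(\ff )\leq \degd P$. The inequality is
strict if and only if $P^{\bd }$ is a relation, and otherwise
$P(\ff )^{\w }=P^{\bd }(\ff ^{\w })$.

The next theorem, proved in Section~\ref{sect:ineq}, bounds the loss of degree.

\begin{theorem}\label{thm:ineq}
If $\ff $ satisfies {\rm (\ref{eq:hyp})}, then every nonzero $P\in \ky $
satisfies
$$
\degw P(\ff )\geq
\left( 1-\frac{\nabla (\ff )}{\alpha (\ff )}\right) \degd P .
$$
\end{theorem}

If $r=2$ and a relation exists, then $\alpha (\ff )=\lcm (d_1,d_2)$. In
characteristic zero, this case is the inequality of
Shestakov-Umirbaev~\cite{SU'}, as refined by Makar-Limanov and Yu~\cite{MY}.
The generalizations of Kuroda~\cite{SUineq} and V\'en\'ereau~\cite{Ven}, and
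Kuroda's version in positive characteristic~\cite{Kp}, treat one polynomial at
a time over the subalgebra generated by the others. In characteristic zero,
their method gives Theorem~\ref{thm:ineq} when the relations generate a
principal ideal (cf.~\cite[Section 4]{BV}). The point of
Theorem~\ref{thm:ineq} is that the same constant works for an ideal of any
height.

For automorphisms, we obtain a relation of small degree.

\begin{theorem}\label{thm:main}
Let $F=(f_1,\ldots ,f_n)\in \Aut _k\kx $ and $\w \in (\R _{>0})^n$, and put
$d_i=\degw f_i$. If $|\bd |>|\w |$, then $f_1^{\w },\ldots ,f_n^{\w }$ satisfy
a relation of $\bd $-degree at most
$$
|\bd |-|\w |+\max \{ w_1,\ldots ,w_n\} .
$$
\end{theorem}

The bound is attained by $(x_1,\ldots ,x_{n-1},x_n+x_1^s)$ for $s\geq 2$ and
$\w =(1,\ldots ,1)$.

Let us derive Theorem~\ref{thm:main} from Theorem~\ref{thm:ineq}. The Jacobian
of $F$ is a nonzero constant. Hence, (\ref{eq:hyp}) holds, and
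$\nabla :=\nabla (F)=|\bd |-|\w |$. We claim that
$k[f_1^{\w },\ldots ,f_n^{\w }]\neq \kx $. Otherwise, the leading forms define
an automorphism, and so $df_1^{\w }\wedge \cdots \wedge df_n^{\w }$ is a
nonzero constant multiple of $dx_1\wedge \cdots \wedge dx_n$. This form is
homogeneous of degree $|\bd |$, which contradicts $|\bd |>|\w |$.

Choose $l$ with $x_l\notin k[f_1^{\w },\ldots ,f_n^{\w }]$, and write
$x_l=P(f_1,\ldots ,f_n)$. Then $P^{\bd }$ is a relation, for otherwise
$x_l=P^{\bd }(f_1^{\w },\ldots ,f_n^{\w })$. Thus,
$\alpha :=\alpha (F)\leq \degd P$. If $\alpha \leq \nabla $, we are done. If
$\alpha >\nabla $, then Theorem~\ref{thm:ineq} gives
$$
w_l\geq \left( 1-\frac{\nabla }{\alpha }\right) \degd P\geq \alpha -\nabla .
$$
This proves Theorem~\ref{thm:main}.

Finally, take $\w =(1,\ldots ,1)$. If $|\bd |>n$, then
Theorem~\ref{thm:total} (i) follows from Theorem~\ref{thm:main} and
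(\ref{eq:rho}). If $|\bd |=n$, then $\bd =(1,\ldots ,1)$, and
$\rho (\bd )=1=|\bd |-n+1$.

\section{A generalization of the Shestakov-Umirbaev inequality}
\label{sect:ineq}

This section is devoted to Theorem~\ref{thm:ineq}. The known proofs
differentiate $P$, and show that a large loss of degree forces $P^{\bd }$ to
vanish to high order on the variety defined by the relations. If this variety
is a hypersurface, then a high power of its equation divides $P^{\bd }$. In
higher codimension, there is no such divisibility. We instead build from $P$ a
polynomial which behaves like a fractional power of $P$. Extracting such
powers by Frobenius is the idea behind test ideals (cf.~\cite{BMS}), and the
comparison of degrees is in the spirit of the theorems of \cite{ELS,HH} on
symbolic powers.

For the moment, let $k$ be a finite field of characteristic $p$. For $\eta $
as in (\ref{eq:form}), define
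$$
C(\eta )=\sum _{\bu ,I}c_{p\bu ,I}^{1/p}\,\x ^{\bu }\theta _I .
$$
On closed forms, this is the Cartier operator. Its properties are classical
(cf.~\cite[Theorem 7.2]{Katz}), but we include a proof of those we need.

\begin{lemma}\label{lem:Cartier}
The map $C$ is additive, and the following hold for all forms $\eta $ and all
$g,g_1,\ldots ,g_r\in \kx $.

\nd {\rm (i)} $\degw C(\eta )\leq (1/p)\degw \eta $.

\nd {\rm (ii)} $C(g^p\eta )=gC(\eta )$ and $C(d\eta )=0$.

\nd {\rm (iii)}
$C\bigl((g_1\cdots g_r)^{p-1}dg_1\wedge \cdots \wedge dg_r\bigr)
=dg_1\wedge \cdots \wedge dg_r$.
\end{lemma}
\begin{proof}
Additivity, (i) and the first part of (ii) are immediate. The form
$d(\x ^{\bu }\theta _I)=\x ^{\bu }(\sum _iu_i\theta _i)\wedge \theta _I$
vanishes if $\bu \in p\Z ^n$, and is killed by $C$ if $\bu \notin p\Z ^n$.
This proves the second part of (ii).

For (iii), put $\Phi (\eta )=\sum c_{\bu ,I}^p\x ^{p\bu }\theta _I$. Then
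$\Phi $ preserves sums and exterior products, $\Phi (\eta )$ is closed, and
$C(\Phi (\eta ))=\eta $. We show that $g^{p-1}dg-\Phi (dg)$ is exact. If
$g=c\x ^{\bu }$, then this form is zero, because $u_i^p=u_i$ in $k$. The
general case follows by induction on the number of terms from the identity
$$
(g+h)^{p-1}d(g+h)-g^{p-1}dg-h^{p-1}dh=d\bigl(S(g,h)\bigr),
$$
where $S=((X+Y)^p-X^p-Y^p)/p\in \Z [X,Y]$. The product of a closed form and an
exact form is exact. Hence,
$(g_1\cdots g_r)^{p-1}dg_1\wedge \cdots \wedge dg_r$ differs from
$\Phi (dg_1\wedge \cdots \wedge dg_r)$ by an exact form. Now apply $C$.
\end{proof}

Let $\ff $ satisfy (\ref{eq:hyp}), and write $\one =(1,\ldots ,1)\in \Z ^r$.
For a power $q=p^s$ and $G=\sum c_{\ba }\y ^{\ba }\in \ky $, define
$$
T_q(G)=\sum _{\bv \in \Zn ^r}c_{q(\bv +\one )-\one }^{1/q}\,\y ^{\bv }.
$$
Then $T_q$ is the $s$-th iterate of $T_p$. We claim that
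\begin{equation}\label{eq:T}
C^s(G(\ff )\omega )=T_q(G)(\ff )\,\omega .
\end{equation}
It is enough to check this for $s=1$ and $G=\y ^{\ba }$. If $p\nmid a_i+1$ for
some $i$, then $\ff ^{\ba }\omega $ is, up to sign, the differential of
$(a_i+1)^{-1}f_i\ff ^{\ba }\bigwedge _{l\neq i}df_l$. So both sides of
(\ref{eq:T}) are zero. Otherwise, $\ba =p\bv +(p-1)\one $ for some
$\bv \in \Zn ^r$, and both sides are $\ff ^{\bv }\omega $ by
Lemma~\ref{lem:Cartier} (ii) and (iii).

The following proposition provides the fractional powers.

\begin{proposition}\label{prop:root}
Let $k$ be a finite field of characteristic $p$, and let $\ff $ satisfy
{\rm (\ref{eq:hyp})}. Let $0\neq P\in \ky $ and $D=\degd P$, and let
$e\in \R $ be such that $\degw P(\ff )\leq e$. For each $j\in \N $ and each
power $q$ of $p$, there exists $0\neq Q\in \ky $ such that
$$
\degd Q\leq \frac{j}{q}D\quad \text{and}\quad
\degd Q-\degw Q(\ff )\geq \frac{j}{q}(D-e)-\nabla (\ff ).
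$$
\end{proposition}
\begin{proof}
Let $\y ^{\ba }$ be the lexicographically largest monomial of $P^{\bd }$. Then
$\y ^{j\ba }$ occurs in $P^j$. Put $v_i=\lfloor ja_i/q\rfloor $, and define
$\bb $ by
$$
j\ba +\bb +\one =q(\bv +\one ).
$$
We have $0\leq b_i\leq q-1$ for each $i$. Set $G=\y ^{\bb }P^j$ and
$Q=T_q(G)$. The monomial $\y ^{j\ba +\bb }$ occurs in $G$, and has the largest
$\bd $-degree among the monomials of $G$. By the definition of $T_q$, it
follows that $\y ^{\bv }$ occurs in $Q$, and has the largest $\bd $-degree
among the monomials of $Q$. Thus, $Q\neq 0$ and
$\degd Q=\bv \cdot \bd \leq jD/q$. We also get
\begin{equation}\label{eq:A}
q(\degd Q+|\bd |)=jD+\bb \cdot \bd +|\bd |.
\end{equation}
On the other hand, $\degw G(\ff )\leq je+\bb \cdot \bd $. So (\ref{eq:T}) and
Lemma~\ref{lem:Cartier} (i) give
\begin{equation}\label{eq:B}
q(\degw Q(\ff )+\degw \omega )\leq je+\bb \cdot \bd +\degw \omega .
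\end{equation}
Subtracting (\ref{eq:B}) from (\ref{eq:A}), we obtain
$$
q\bigl(\degd Q-\degw Q(\ff )+\nabla (\ff )\bigr)\geq j(D-e)+\nabla (\ff ).
$$
Since $\nabla (\ff )\geq 0$, the assertion follows.
\end{proof}

We now prove Theorem~\ref{thm:ineq} over an arbitrary field $k$. Put
$D=\degd P$, $\alpha =\alpha (\ff )$ and $\nabla =\nabla (\ff )$. There is
nothing to prove if $\degw P(\ff )=D$. So assume that $\degw P(\ff )<D$, in
which case $\alpha <\infty $. It suffices to show that
\begin{equation}\label{eq:goal}
\alpha \leq \frac{\nabla D}{D-e}
\quad \text{for every real $e$ with }\degw P(\ff )\leq e<D,
\end{equation}
since this inequality is equivalent to $e\geq (1-\nabla /\alpha )D$.

First, suppose that $k$ is finite. If $j/q>\nabla /(D-e)$, then the polynomial
$Q$ in Proposition~\ref{prop:root} satisfies $\degw Q(\ff )<\degd Q$. Hence,
$Q^{\bd }$ is a relation, and so $\alpha \leq jD/q$. The numbers $j/q$ are
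dense in $\R _{>0}$. Therefore, (\ref{eq:goal}) holds.

Next, let $k$ be arbitrary. By the definition of $\alpha $, the finitely many
polynomials $(\ff ^{\w })^{\ba }$ with $\ba \cdot \bd <\alpha $ are linearly
independent over $k$. Choose a nonzero maximal minor $\mu $ of their matrix of
coefficients. Let $A$ be the subring of $k$ generated by $\mu ^{-1}$, the
nonzero coefficients of $f_1,\ldots ,f_r$, $P$ and $\omega $, and the inverses
of these coefficients. Since $A$ is a finitely generated ring, its quotient by
a maximal ideal is a finite field. Reduction to this field preserves
$\bd $, $D$, $\degw \omega $ and $\nabla $, and commutes with taking the
leading forms of the $f_i$. It does not increase $\degw P(\ff )$. It does not
decrease $\alpha $, because $\mu $ is a unit of $A$. Thus, (\ref{eq:goal})
over the finite field implies (\ref{eq:goal}) over $k$. The proof of
Theorem~\ref{thm:ineq}, and with it the proofs of Theorem~\ref{thm:main} and
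Theorem~\ref{thm:total} (i), are now complete.

\section{A generalization of Zygad\l o's construction}\label{sect:constr}

We prove Theorem~\ref{thm:total} (ii) by adapting the construction of
\cite{Zyg} to $n$ variables and any characteristic.

Write $\bc \in \Z ^m$ as $\bc ^+-\bc ^-$, where $\bc ^+,\bc ^-\in \Zn ^m$ have
disjoint supports. For $\bd \in \N ^m$ with $m\geq 2$, the number
$\rho (\bd )$ is the minimum of $\bc ^+\cdot \bd $ over the nonzero
$\bc \in \Z ^m$ with $\bc \cdot \bd =0$. We say that $\bc $ is {\it minimal}
for $\bd $ if it attains this minimum. Then $-\bc $ is also minimal. Moreover,
$\bc $ is primitive, has at least two nonzero entries, and satisfies
$|c_i|d_i\leq \rho (\bd )$ for all $i$.

After permuting the components, we may assume that $d_1\leq \cdots \leq d_n$
and $\rho :=\rho (\bd )\leq d_n$. Let $H=\Zn d_1+\cdots +\Zn d_{n-1}$. If
$d_n=\sum _{i<n}a_id_i$ belongs to $H$, then, as in
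\cite[Proposition 2.2]{345}, we take $f_i=x_i+x_n^{d_i}$ for $i<n$ and
$f_n=x_n+\prod _{i<n}f_i^{a_i}$.

Assume that $d_n\notin H$, and let $\bc $ be minimal for $\bd $ with
$c_n\geq 0$. If $c_n>0$, then $\bc ^+\cdot \bd \leq d_n$ forces
$\bc ^+=(0,\ldots ,0,1)$, and so $d_n=\bc ^-\cdot \bd \in H$. Hence, $c_n=0$
and $\rho \in H$. Choose $l\in \Zn $ such that
$\epsilon :=\rho +ld_1-d_n$ satisfies $0\leq \epsilon <d_1$. Since
$d_n\notin H$, we have $\epsilon \geq 1$. Since $\bc $ is primitive, there is
$j<n$ such that $c_j\neq 0$ in $k$. Define
\begin{gather*}
f_j=x_j+x_n^{d_j}+x_n^{d_j-\epsilon },\qquad
f_i=x_i+x_n^{d_i}\quad (i\neq j,n),\\
f_n=x_n+f_1^lg,\quad \text{where}\quad
g=\prod _{i<n}f_i^{c_i^+}-\prod _{i<n}f_i^{c_i^-}.
\end{gather*}
Then $(f_1,\ldots ,f_n)$ is tame, and $\deg f_i=d_i$ for $i<n$. The polynomial
$$
g(0,\ldots ,0,x_n)=x_n^{\rho }
\bigl((1+x_n^{-\epsilon })^{c_j^+}-(1+x_n^{-\epsilon })^{c_j^-}\bigr)
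$$
has leading term $c_jx_n^{\rho -\epsilon }$. A monomial of $g$ which involves
some $x_i$ with $i<n$ has degree at most $\rho -d_i+1\leq \rho -\epsilon $.
Thus, $\deg g=\rho -\epsilon $. Since $d_n\geq d_1>1$, we get
$\deg f_n=ld_1+\rho -\epsilon =d_n$, as required.

\section{Proof of Theorem~\ref{thm:count}}\label{sect:count}

Put $\mathcal{U}_n=\{ \bd \in \N ^n\mid \rho (\bd )<|\bd |\} $. By
Theorem~\ref{thm:total}, we have
$$
\M _n\subset \mdeg \T _n(k)\subset \mdeg (\Aut _k\kx )\subset \mathcal{U}_n.
$$
So we need an upper bound for $\mathcal{U}_n$, a lower bound for $\M _n$, and
an upper bound for their difference. A {\it box} in $\N ^m$ is a set
$B=\{ \bd \in \N ^m\mid D_i\leq d_i<2D_i\text{ for all }i\} $, where
$D_1,\ldots ,D_m\in \{ 1,2,4,\ldots \} $. The boxes form a partition of
$\N ^m$.

\begin{lemma}\label{lem:box}
Let $m\geq 2$, and let $B$ be a box with $D_i\leq X$ for all $i$. Then the
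number of $\bd \in B$ with $\rho (\bd )\leq X$ is $\ll X^{m-1}$.
\end{lemma}
\begin{proof}
The box has $V:=D_1\cdots D_m$ elements, so we may assume that $V>X^{m-1}$.
Then $D_iD_j>X$ whenever $i\neq j$. For $\bc \in \Z ^m$, put
$Y(\bc )=\max _i|c_i|D_i$. Each $\bd $ in question satisfies
$\bc \cdot \bd =0$ for some primitive $\bc $ which has at least two nonzero
entries and $Y(\bc )\leq X$.

Fix such a vector $\bc $, and take $j$ with $|c_j|D_j=Y(\bc )$. Then
$|c_j|\leq X/D_j<D_i$ for $i\neq j$. A solution of $\bc \cdot \bd =0$ is
determined by $(d_i)_{i\neq j}$, and we have
$\sum _{i\neq j}c_id_i\equiv 0\pmod{c_j}$. Since $\bc $ is primitive, this
congruence has $|c_j|^{m-2}$ solutions in $(\Z /c_j\Z )^{m-1}$. For $i\neq j$,
each residue class contains at most $2D_i/|c_j|$ integers in $[D_i,2D_i)$.
Hence, $B$ contains at most $2^{m-1}V/Y(\bc )$ solutions of
$\bc \cdot \bd =0$.

Let $0<Y\leq X$. If some $\bc $ as above has $Y(\bc )\leq Y$, then at least
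two of the $D_i$ are at most $Y$. So the number of such $\bc $ is at most
$$
\prod _{i=1}^m\frac{2Y+D_i}{D_i}\leq \frac{(3Y)^2(3X)^{m-2}}{V}.
$$
Thus, the vectors with $Y/2<Y(\bc )\leq Y$ account for $\ll YX^{m-2}$ elements
of $B$. Summing over $Y=X,X/2,X/4,\ldots $ proves the lemma.
\end{proof}

In what follows, we put $m=n-1$ and $\bd '=(d_1,\ldots ,d_m)$.

\medskip

\nd {\it The upper bound.} Consider a box in $\N ^n$ with $\max _iD_i=D$. Its
elements satisfy $|\bd |<2nD$. By Lemma~\ref{lem:box} with $X=2nD$, it
contains $\ll D^m$ elements of $\mathcal{U}_n$. For each $D\leq N$, there are
$\ll (\log N)^m$ such boxes. Summing over the powers $D\leq N$ of $2$, we get
$\#_N\mathcal{U}_n\ll N^m(\log N)^m$.

\medskip

\nd {\it The lower bound.} Put $\tau =1/(2n)$, and let $E$ be the set of
$\bd '\in \N ^m$ with $N^{1-\tau }\leq d_i\leq N/m$ for all $i$. Give $\bd '$
the mass $1/(d_1\cdots d_m)$. Then $E$ has mass $\gg (\log N)^m$. Call
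$\bd '\in E$ {\it bad} if $\bc \cdot \bd '=0$ for some nonzero
$\bc \in \Z ^m$ with $|c_i|\leq N^{\tau }$ for all $i$. There are
$\ll N^{m\tau }$ such vectors $\bc $. For each of them, one entry of $\bd '$
is determined by the others. So the bad elements have total mass
$$
\ll N^{m\tau }N^{\tau -1}(\log N)^{m-1}=N^{-1/2}(\log N)^{m-1}.
$$
If $\bd '\in E$ is not bad, then the numbers $\ba \cdot \bd '$, where
$0\neq \ba \in \Zn ^m$ and $a_i\leq N/(md_i)$ for all $i$, are distinct
elements of $[1,N]$. There are $\gg N^m/(d_1\cdots d_m)$ of them. If $d_n$ is
one of these numbers, then $\rho (\bd ',d_n)\leq d_n$, and so
$(\bd ',d_n)\in \M _n$. Therefore, $\#_N\M _n\gg N^m(\log N)^m$.

\medskip

\nd {\it The difference.} We have $\mathcal{U}_2=\M _2$, so let $m\geq 2$. By
symmetry, it is enough to count the $\bd $ with
$$
d_1\leq \cdots \leq d_n\leq N\quad \text{and}\quad d_n<\rho (\bd )<|\bd |.
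$$
Let $\bc $ be minimal for $\bd $ with $c_n\geq 0$.

Suppose that $c_n=0$. Then $\rho (\bd ')=\rho (\bd )<nN$, and
$\rho (\bd ')-|\bd '|<d_n<\rho (\bd ')$. For $\bd '$ in a box with
$\max _iD_i=D$, this leaves $\ll D$ values of $d_n$. By Lemma~\ref{lem:box}
with $X=nN$, the box contains $\ll N^{m-1}$ possible $\bd '$. For each
$D\leq N$, there are $\ll (\log N)^{m-1}$ such boxes. Hence, this case
contributes $\ll N^m(\log N)^{m-1}$.

Suppose that $c_n>0$. Then $c_n<n$, and $|c_i|d_i<nN$ for all $i$. We claim
that $|c_i|d_i\leq n^2d_m$ for at least one $i\leq m$. If $c_n=1$, then
$c_i>0$ for some $i\leq m$, because $\rho (\bd )>d_n$. For this $i$, we have
$c_id_i\leq \rho (\bd )-d_n<|\bd '|\leq nd_m$. If $c_n\geq 2$, then
$2d_n<|\bd |$ gives $d_n<nd_m$, and so $|c_i|d_i<nd_n<n^2d_m$ for every $i$.
This proves the claim. Consequently, for a given $\bd '$, the number of
possible $\bc $ is
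$$
\ll \sum _{i=1}^m\frac{d_m}{d_i}\prod _{j\leq m,\ j\neq i}\frac{N}{d_j}
\ll \frac{N^{m-1}}{d_1\cdots d_{m-1}}.
$$
Since $\bc $ and $\bd '$ determine $d_n$, summing over $\bd '\in [1,N]^m$
shows that this case also contributes $\ll N^m(\log N)^{m-1}$.
Theorem~\ref{thm:count} follows.

\section{Applications}\label{sect:appl}

We first give an explicit excluded tuple in each dimension.

\begin{corollary}
Put $d_i=(n+1)^{n+1}+(n+1)^i$ for $i=1,\ldots ,n$. Then no automorphism of
$\kx $ has multidegree $\bd $.
\end{corollary}
\begin{proof}
We have $|\bd |<(n+1)^{n+2}$. So, if $\ba \in \Zn ^n$ and
$\ba \cdot \bd <|\bd |$, then $a_1+\cdots +a_n\leq n$. In this case, $a_i$ is
the digit of $(n+1)^i$ in the expansion of $\ba \cdot \bd $ in base $n+1$.
Hence, $\ba \cdot \bd $ determines $\ba $. Thus, $\rho (\bd )\geq |\bd |$, and
Theorem~\ref{thm:total} (i) applies.
\end{proof}

In three variables, we get a Kara\'s type theorem, in the sense of
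\cite{KarasType}, which requires neither tameness nor characteristic zero.

\begin{corollary}
Let $n=3$, and let $d_1\leq d_2\leq d_3$ be positive integers for which none
of the following holds:

\nd {\rm (1)} $\lcm (d_1,d_2)\leq d_1+d_2+d_3-2$.

\nd {\rm (2)} $d_2$ divides $ad_1+d_3$ for some $a\in \N $ with
$(a-1)d_1\leq d_2-2$.

\nd {\rm (3)} $d_1$ divides $d_2+d_3$.

\nd {\rm (4)} $d_3\leq d_1+d_2-2$, and $2d_3$ belongs to $\Zn d_1+\Zn d_2$.

\nd Then $(d_1,d_2,d_3)$ is the multidegree of an automorphism if and only if
$d_3$ belongs to $\Zn d_1+\Zn d_2$.
\end{corollary}
\begin{proof}
The ``if'' part follows from Theorem~\ref{thm:total} (ii). Conversely, let
$\bd $ be a multidegree, and let $\bc $ be minimal for $\bd $ with
$c_3\geq 0$. Then $\bc ^+\cdot \bd \leq |\bd |-2$ by Theorem~\ref{thm:total}
(i). If $c_3=0$, then (1) holds. If $c_3>0$, then this inequality leaves only
$$
\bc ^+=(0,0,1),\quad (a,0,1)\text{ with }a\geq 1,\quad (0,1,1),\quad (0,0,2).
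$$
The last three cases give (2), (3) and (4), respectively. Hence,
$\bc ^+=(0,0,1)$, and $d_3=\bc ^-\cdot \bd $ belongs to $\Zn d_1+\Zn d_2$.
\end{proof}

Kara\'s-Zygad\l o~\cite{KZ,KZ2} found infinitely many multidegrees in three
variables which are realized only by wild automorphisms. We can now determine
the order of magnitude of their number. For the lower bound, we use
automorphisms of Nagata type, as they did, and the following theorem of theirs
(\cite[Theorem 2.1]{KZ}; see also \cite[Corollary 6.3]{KarasType}). If
$\mathop{\rm char}k=0$ and $3\leq d_1\leq d_2\leq d_3$, where $d_1$ and $d_2$
are odd and coprime, then $(d_1,d_2,d_3)\in \mdeg \T _3(k)$ implies
$d_3\in \Zn d_1+\Zn d_2$.

\begin{corollary}\label{cor:wild}
If $n=3$ and $k$ has characteristic zero, then
$$
\#_N\bigl(\mdeg (\Aut _k\kx )\setminus \mdeg \T _3(k)\bigr)\asymp N^2\log N.
$$
\end{corollary}
\begin{proof}
The upper bound is contained in Theorem~\ref{thm:count}. Let $d_1\geq 3$ and
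$d_2$ be odd and coprime, and let $a\in \N $ satisfy $2ad_1<d_2$. Put
\begin{gather*}
f_1=x_1+x_2^{d_1},\qquad z=x_3+x_2^{d_2-2ad_1},\qquad h=f_1^az-x_2^2,\\
f_2=x_2+f_1^ah,\qquad f_3=z+2x_2h+f_1^ah^2.
\end{gather*}
Since $f_1^af_3-f_2^2=h$, the algebra $k[f_1,f_2,f_3]$ contains successively
$h$, $x_2$, $z$, $x_1$ and $x_3$. So $(f_1,f_2,f_3)$ is an automorphism. We
have $\deg h=d_2-ad_1$, and hence the multidegree is $(d_1,d_2,d_3)$ with
$d_3=2d_2-ad_1>d_2$. If $d_3=ud_1+vd_2$ with $u,v\in \Zn $, then $v\leq 1$ and
$d_1$ divides $(2-v)d_2$, which is impossible. By the theorem quoted above,
$(d_1,d_2,d_3)\notin \mdeg \T _3(k)$.

Now take odd $d_1$ with $3\leq d_1\leq \sqrt{N}$, odd $d_2$ prime to $d_1$
with $N/4<d_2\leq N/2$, and $1\leq a\leq N/(8d_1)$. The resulting triples are
distinct and lie in $[1,N]^3$. Their number is
$\gg N^2\sum _{d_1}\varphi (d_1)/d_1^2\gg N^2\log N$, where $\varphi $ is
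Euler's function.
\end{proof}

Our last application concerns the additive group. For $n=2$, it says that one
of the two degrees divides the other, as is known from the theorem of
Rentschler~\cite{Ren} and Miyanishi~\cite{Miy}.

\begin{corollary}
Let $\sigma :\kx \to \kx [t]$ define an action of the additive group on affine
$n$-space, and put $d_i=\deg _t\sigma (x_i)$. If no $x_i$ is invariant, then
$\rho (\bd )\leq |\bd |$.
\end{corollary}
\begin{proof}
Put $\ff =(\sigma (x_1),\ldots ,\sigma (x_n))$, and give $t$ the weight $1$
and each $x_i$ the weight $0$. Since $(\ff ,t)$ is an automorphism of
$k[\x ,t]$, condition (\ref{eq:hyp}) holds, and $\nabla (\ff )\leq |\bd |$.
The ring of invariants has transcendence degree $n-1\geq 1$, so there is a
nonconstant $P$ with $P(\ff )=P(\x )$. Then $\degw P(\ff )=0<\degd P$. By
Theorem~\ref{thm:ineq}, we get $\alpha (\ff )\leq \nabla (\ff )$. The
assertion follows from (\ref{eq:rho}).
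\end{proof}

\begin{thebibliography}{99}

\bibitem{BMS} M.~Blickle, M.~Musta\c{t}\u{a} and K.~E.~Smith, Discreteness and
rationality of $F$-thresholds, Michigan Math.\ J.\ {\bf 57} (2008), 43--61.

\bibitem{BV} P.~Bonnet and S.~V\'en\'ereau, Relations between the leading
terms of a polynomial automorphism, J.\ Algebra {\bf 322} (2009), 579--599;
arXiv:0808.1821.

\bibitem{ELS} L.~Ein, R.~Lazarsfeld and K.~E.~Smith, Uniform bounds and
symbolic powers on smooth varieties, Invent.\ Math.\ {\bf 144} (2001),
241--252.

\bibitem{HH} M.~Hochster and C.~Huneke, Comparison of symbolic and ordinary
powers of ideals, Invent.\ Math.\ {\bf 147} (2002), 349--369.

\bibitem{Jung} H.~Jung, \"Uber ganze birationale Transformationen der Ebene,
J.\ Reine Angew.\ Math.\ {\bf 184} (1942), 161--174.

\bibitem{345} M.~Kara\'s, There is no tame automorphism of ${\bf C}^3$ with
multidegree $(3,4,5)$, Proc.\ Amer.\ Math.\ Soc.\ {\bf 139} (2011), 769--775.

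\bibitem{Karas} M.~Kara\'s, Multidegrees of tame automorphisms of ${\bf C}^n$,
Dissertationes Math.\ {\bf 477} (2011); arXiv:1103.1217.

\bibitem{KZ} M.~Kara\'s and J.~Zygad\l o, On multidegrees of tame and wild
automorphisms of ${\bf C}^3$, J.\ Pure Appl.\ Algebra {\bf 215} (2011),
2843--2846.

\bibitem{KZ2} M.~Kara\'s and J.~Zygad\l o, Wild multidegrees of the form
$(d,d_2,d_3)$ for given $d$ greater than or equal to $3$, arXiv:1201.0734.

\bibitem{Katz} N.~M.~Katz, Nilpotent connections and the monodromy theorem,
Publ.\ Math.\ IH\'ES {\bf 39} (1970), 175--232.

\bibitem{Kulk} W.~van der Kulk, On polynomial rings in two variables, Nieuw
Arch.\ Wisk.\ (3) {\bf 1} (1953), 33--41.

\bibitem{SUineq} S.~Kuroda, A generalization of the Shestakov-Umirbaev
inequality, J.\ Math.\ Soc.\ Japan {\bf 60} (2008), 495--510.

\bibitem{KarasType} S.~Kuroda, On the Kara\'s type theorems for the
multidegrees of polynomial automorphisms, arXiv:1303.3703.

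\bibitem{Kp} S.~Kuroda, Nagata's conjecture on a polynomial automorphism in
positive characteristic, arXiv:2609.14611.

\bibitem{MY} L.~Makar-Limanov and J.-T.~Yu, Degree estimate for subalgebras
generated by two elements, J.\ Eur.\ Math.\ Soc.\ {\bf 10} (2008), 533--541.

\bibitem{Miy} M.~Miyanishi, $G_a$-action of the affine plane, Nagoya Math.\
J.\ {\bf 41} (1971), 97--100.

\bibitem{Ren} R.~Rentschler, Op\'erations du groupe additif sur le plan
affine, C.\ R.\ Acad.\ Sci.\ Paris S\'er.\ A {\bf 267} (1968), 384--387.

\bibitem{SU'} I.~Shestakov and U.~Umirbaev, Poisson brackets and two-generated
subalgebras of rings of polynomials, J.\ Amer.\ Math.\ Soc.\ {\bf 17} (2004),
181--196.

\bibitem{SU} I.~Shestakov and U.~Umirbaev, The tame and the wild automorphisms
of polynomial rings in three variables, J.\ Amer.\ Math.\ Soc.\ {\bf 17}
(2004), 197--227.

\bibitem{SunChen} X.~Sun and Y.~Chen, Multidegrees of tame automorphisms in
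dimension three, Publ.\ Res.\ Inst.\ Math.\ Sci.\ {\bf 48} (2012), 129--137.

\bibitem{Ven} S.~V\'en\'ereau, A parachute for the degree of a polynomial in
algebraically independent ones, Math.\ Ann.\ {\bf 349} (2011), 589--597.

\bibitem{Zyg} J.~Zygad\l o, On multidegrees of polynomial automorphisms of
${\bf C}^3$, arXiv:0903.5512.

\end{thebibliography}

\end{document}
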